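\documentclass[12pt]{article}
\usepackage{amssymb, amsmath}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\p}{\partial}
\renewcommand{\a}{\alpha}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\begin{document}

\begin{center}
{\bf\Large Coxeter discriminants and stability conditions\\[2mm] for Dynkin quivers}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{5mm}

\begin{abstract}
\noindent For every Dynkin quiver and every $N\ge 3$ we identify the space of stability conditions on its $N$-Calabi--Yau category with the universal cover of the complement to the Coxeter discriminant. The central charges become the twisted periods of the logarithmic Frobenius structure. Their limits on the strata of the discriminant are the twisted periods of the restricted $\vee$-systems of Feigin and Veselov. Letting $N$ tend to infinity, we prove that the stability space of the derived category of the quiver is the base of the universal unfolding of the simple singularity, with oscillatory integrals as central charges. This confirms Takahashi's conjecture in all $ADE$ types.
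\end{abstract}

\section{Introduction}

A Dynkin quiver $Q$ with root system $R\subset V^*$ and Weyl group $W$ gives rise to two complex manifolds of the same dimension. One is the orbit space $M=V/W$, which is a Frobenius manifold and the base of the universal unfolding of a simple singularity. The other is Bridgeland's space \cite{Br1} of stability conditions on the derived category $D^b(Q)$. A conjecture going back to Takahashi \cite{T} says that they are isomorphic, and the central charges are expected to be the oscillatory integrals (see also \cite{KST, BQS}).

The conjecture has a version for the $N$-Calabi--Yau category $\cD_N(Q)$. It involves Dubrovin's almost dual, or logarithmic, multiplication \cite{D}
\begin{equation}\label{mult}
u*v=\sum_{\a\in R_+}\frac{\a(u)\a(v)}{\a(x)}\,\a^\vee
\end{equation}
on the complement $V^\reg$ to the mirrors. The stability space of $\cD_N(Q)$ should be the universal cover of $V^\reg$, and the central charges should be the {\it twisted periods}, that is, solutions of
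\begin{equation}\label{tw}
\p_u\p_v Z=\nu\,\p_{u*v}Z \quad (u,v\in V),\qquad \nu=\frac{N-2}{2}.
\end{equation}
Ikeda and Qiu \cite{IQ} formulated it in these terms, allowing also non-integer $N$.

For $N=2$ the twisted periods are linear, and the covering was found by Bridgeland \cite{Br2}. Bridgeland, Qiu and Sutherland \cite{BQS} proved both conjectures for $A_2$. Type $A_n$ is due to Ikeda \cite{I} for $\cD_N(Q)$ and to Haiden, Katzarkov and Kontsevich \cite{HKK} for $D^b(Q)$. These two proofs describe stability conditions by quadratic differentials, following Bridgeland and Smith \cite{BS}, whose theory also covers type $D$ for $N=3$. That method needs a surface model of the category. For all Dynkin quivers the spaces are known to be contractible \cite{QW, AMY}. This does not determine their complex structure or the central charge, and to our knowledge both conjectures have remained open for $E_6$, $E_7$ and $E_8$.

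In this paper we prove them for all Dynkin quivers and all integers $N\ge3$, by an argument independent of the type.

The idea comes from Feigin and Veselov \cite{FV}. They found that the poles of (\ref{mult}) cancel along every intersection of mirrors, so that each stratum of the discriminant inherits a structure of the same kind (a related result is in \cite{CHL}). If the conjecture is true, the stability space must have such strata too. We construct them, as the loci where a subcategory becomes massless, by splitting off the singular part of the central charge. With the strata added, the space is compact modulo scaling. Restricting successively to a flag of strata shows that it carries enough holomorphic functions, and these functions turn out to be the roots. The derived category is then reached as the limit $N\to\infty$.

Boundaries made of massless objects were studied in general in \cite{Bo, BPPW}, and for type $A$ with $N=3$ by means of quadratic differentials in \cite{BMQS, BMS}. Here we need holomorphic charts on this boundary in the absence of a surface.

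\section{Twisted periods, Calabi--Yau categories and stability conditions}

Let $Q$ be a disjoint union of $ADE$ quivers with $n$ vertices in total. Let $\a_1,\dots,\a_n$ be the simple roots, $B$ the braid group, and $P$ the kernel of $B\to W$. For connected $Q$ we denote the Coxeter number by $h$. In (\ref{mult}) the coroots satisfy $\a(\a^\vee)=2$. The connection
$$\nabla^\nu_uv=\p_uv+\nu\,u*v$$
on $V^\reg$ is flat and torsion free, and (\ref{tw}) is the equation for its flat coordinates.

Let $X$ be an intersection of mirrors and $X^\reg$ the complement in $X$ to the remaining mirrors. If the holomorphic vector fields $u,v$ are tangent to all the mirrors containing $X$, then by \cite[Section 3]{FV} their product has the limit
\begin{equation}\label{restr}
u*_Xv=\sum_{\a\in R_+,\ \a|_X\ne0}\frac{\a(u)\a(v)}{\a(x)}\,\a^\vee
\end{equation}
on $X^\reg$, and this limit is tangent to $X$. Up to a constant factor it is the multiplication of the restricted $\vee$-system.

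Fix $N\ge3$. Let $\cD=\cD_N(Q)$ be the derived category of finite-dimensional dg modules over the Ginzburg $N$-Calabi--Yau algebra of $Q$, and let $K\cong\Z^n$ be its Grothendieck group. There is an exact functor $\iota:D^b(Q)\to\cD$ with
\begin{equation}\label{lagr}
\Hom^i(\iota E,\iota F)=\Hom^i(E,F)\oplus\Hom^{N-i}(F,E)^*
\end{equation}
(see \cite{Ke, KQ}). The images $S_1,\dots,S_n$ of the simple representations are spherical and generate $\cD$. Their twists $T_{S_i}$ define an action of $B$ \cite{ST}. Recall that $T_SS=S[1-N]$.

By a heart we mean the heart of a bounded $t$-structure. We use the following known results.

\begin{enumerate}
\item[(A)] Every heart in $\cD$ or $D^b(Q)$ has finite length, $n$ simple objects and finitely many torsion pairs. Any two hearts are joined by simple tilts \cite{QW, AMY}.
\item[(B)] The hearts in $\cD$ form finitely many $B$-orbits. Each orbit contains a heart whose simple objects are the images under $\iota$ of those of a heart in $D^b(Q)$. The simple objects of any heart in $\cD$ are spherical. Their twists are conjugate to the standard generators and generate $B$ \cite{KQ}.
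\item[(C)] The spaces $\Stab(\cD)$ and $\Stab(D^b(Q))$ are contractible, and $B$ acts freely on $\Stab(\cD)$ \cite{QW, AMY}.
\end{enumerate}

Thus a stability condition $\sigma$ is a heart together with a central charge $Z_\sigma\in\Hom(K,\C)$ whose values on the simple objects are non-zero with arguments in $(0,\pi]$. The map $\sigma\mapsto Z_\sigma$ is a local biholomorphism \cite{Br1}. The stability conditions with a given heart form a {\it cell}. We put
$$\|\sigma\|=\max|Z_\sigma(S)|,$$
where $S$ runs over the simple objects of the heart. For $\lambda$ in the universal cover of $\C^*$, the stability condition $\lambda\sigma$ has central charge $\lambda Z_\sigma$ and phases raised by $\arg\lambda/\pi$. A function has {\it weight} $a$ if this action multiplies it by $\lambda^a$.

Three consequences of (A)--(C) will be used repeatedly. First, the stabiliser of a cell in $B$ is trivial, since it fixes the point where all simple objects have charge $i$. Second, the rotations through bounded angles take a cell into finitely many cells, and so change $\|\sigma\|$ by a bounded factor. Third, different phases in $(0,1]$ give different torsion pairs, so the phases of any $\sigma$ leave a gap whose length is bounded below independently of $\sigma$.

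\begin{lemma}\label{centre}
Let $Q$ be connected, with the simple representations numbered so as to form an exceptional collection. Put $c=T_{S_1}\cdots T_{S_n}$ and $m=(N-2)h+2$. Then $c(\iota E)\cong\iota(\mathbb SE)[1-N]$ for all indecomposable $E$, where $\mathbb S$ is the Serre functor. The full twist $c^h$ acts on $\Stab(\cD)$ by raising all phases by $m$.
\end{lemma}
{\bf Proof.} This is well known, and we recall the reason. For an exceptional pair $(E,F)$ formula (\ref{lagr}) gives $T_{\iota E}(\iota F)=\iota(L_EF)$, where $L_EF$ is the cone of $\Hom^\bullet(E,F)\otimes E\to F$. Hence the product of the twists is invariant under mutations. By \cite{CB}, a shift of $E$ is the last term of a mutated collection $E_1,\dots,E_n$. The first claim now follows from $L_{E_1}\cdots L_{E_{n-1}}E_n=\mathbb SE_n$. Since $\mathbb S^h=[h-2]$, the functor $c^h[m]$ fixes every $S_i$. It therefore fixes a cell pointwise, and so the whole connected space $\Stab(\cD)$. $\Box$

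\medskip

We call a thick subcategory $\cC\subset\cD$ {\it parabolic of rank $r$} if it is generated by $r$ of the simple objects of some heart.

\begin{lemma}\label{parab}
Such a subcategory is equivalent to $\cD_N(Q')$, where $Q'$ is a union of Dynkin quivers with $r$ vertices. The homomorphism $B(\cC)\to B$ of the braid groups takes $P(\cC)$ into $P$ and identifies the root system of $Q'$ with a subsystem of $R$ of rank $r$.
\end{lemma}
{\bf Proof.} By (B) we may assume that $\cC$ is generated by the image of a thick subcategory of $D^b(Q)$. Every such subcategory has the form $D^b(Q')$. By (\ref{lagr}) and Calabi--Yau duality, the images of the simple representations of $Q'$ have the same Ext-algebra as the generators of $\cD_N(Q')$. The higher products vanish for degree reasons, because $Q'$ is a forest and going along an edge and back takes two arguments of total degree $N\ge3$. This gives the equivalence.

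The twists in the simple objects of a heart map to $n$ reflections generating $W$, so their roots are independent. Hence the image of $B(\cC)$ in $W$ has rank $r$, and the standard generators of $B(\cC)$ map to reflections with independent roots. The braid relations then force these roots, up to sign, to form a simple system of type $Q'$. $\Box$

\medskip

The next lemma is an instance of the reduction of simple-minded collections \cite{J}.

\begin{lemma}\label{glue}
Let $\cC$ be generated by some simple objects of a heart $\cA$, and let $F_j$ be the other simple objects. For every heart $\cB$ in $\cC$ there is a unique heart $\cA(\cB)$ in $\cD$ whose simple objects are those of $\cB$ together with objects $F_j(\cB)$ isomorphic to $F_j$ in $\cD/\cC$. The map $\cB\mapsto\cA(\cB)$ is $B(\cC)$-equivariant.
\end{lemma}
{\bf Proof.} A simple tilt at an object of $\cC$ induces a simple tilt in $\cC$ and does not change the other simple objects in $\cD/\cC$. So existence follows from (A).

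Let $F,F'$ be simple objects outside $\cB$ in two such hearts. Both satisfy
$$\Hom(\cB[i],F)=0=\Hom(F,\cB[-i]),\qquad i\ge0.$$
Hence any morphism from $F$ to an object of $\cC$ factors through an object $G$ of the extension closure of the $\cB[i]$, $i\ge1$. Moreover $\Hom(G,F')=\Hom(G[-1],F')=0$. The first vanishing makes the map $\Hom_{\cD}(F,F')\to\Hom_{\cD/\cC}(F,F')$ injective. The second makes it surjective, since any roof can be refined to one with cone $G$. Thus an isomorphism in $\cD/\cC$ lifts to $\cD$, which proves uniqueness. Equivariance follows because $B(\cC)$ acts trivially on the objects of $\cD/\cC$. $\Box$

\section{Restriction of the central charge to the massless strata}\label{strata}

Our first result is the following.

\begin{theorem}\label{main}
For any $N\ge3$ there is a $W$-equivariant biholomorphism
$$x:\Stab(\cD_N(Q))/P\to V^\reg$$
under which the components of the central charge become a system of flat coordinates of $\nabla^\nu$, $\nu=(N-2)/2$. In particular, $\Stab(\cD_N(Q))$ is the universal cover of the complement to the Coxeter discriminant.
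\end{theorem}

\begin{cor}\label{cor}
Along any stratum $X^\reg$ the generators of a parabolic subcategory $\cC$ of rank $\operatorname{codim}X$ become massless. The limiting central charges $K/K(\cC)\to\C$ form a system of twisted periods, with the same $\nu$, of the restricted multiplication (\ref{restr}).
\end{cor}

The proof occupies this section and the next. It goes by induction on $n$, and two further statements are included in the induction.

\begin{enumerate}
\item[(i)] The scaling of stability conditions acts on $V$ diagonally with positive weights, and $x(\sigma)\to0$ if and only if $\|\sigma\|\to0$.
\item[(ii)] Every non-zero point of $V$ is the centre of a chart, in the sense defined below, which identifies its domain $O$ with an open subset of $V$.
\end{enumerate}

For $n=1$ we take $x=Z(S_1)^{1/(N-1)}$. All the statements pass to products. So let $Q$ be connected, $n\ge2$, and assume everything in smaller rank.

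Let $\cC\ne\cD$ be parabolic, so that $\Stab(\cC)/P(\cC)=V_\cC^\reg$. The group $B(\cC)$ acts trivially on $\Lambda_\cC=\Hom(K/K(\cC),\C)$. A {\it lift} over an open set $O\subset V_\cC$ is a $P(\cC)$-equivariant holomorphic map $\psi$ from the preimage of $O$ in $\Stab(\cC)$ to $\Hom(K,\C)$ such that
$$\psi(\tau)|_{K(\cC)}=Z_\tau .$$
It is {\it tame} if it is bounded on the part of each cell lying over a compact subset of $O$. It is {\it normalised} if in addition $0\in O$ and $\psi\to0$ on each cell as $x(\tau)\to0$. There are finitely many cells modulo $P(\cC)$. Hence, by Riemann's extension theorem, two tame lifts differ by a holomorphic map $O\to\Lambda_\cC$.

A normalised lift will be the singular part of the central charge near a stratum. Let $O$ be a product of small balls in $V_\cC\times\Lambda_\cC$ with centre $(0,b_0)$. Its preimage $\tilde O$ in $\Stab(\cC)\times\Lambda_\cC$ is connected. A {\it chart} is a continuous $P(\cC)$-equivariant map $\Phi:\tilde O\to\Stab(\cD)$ with the following properties.

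\begin{enumerate}
\item[(C1)] The central charge of $\Phi(\tau,b)$ is $b+\psi(\tau)$ for a normalised lift $\psi$. The $\tau$-semistable objects are semistable for $\Phi(\tau,b)$, with the same phases.
\item[(C2)] On the semistable objects outside $\cC$ the masses $|Z|$ are bounded below by a positive constant.
\item[(C3)] When $\tau$ runs over a cell, $\Phi(\tau,b)$ stays in finitely many cells.
\end{enumerate}

We allow $\cC=0$, which gives the ordinary local coordinates. The action of $B$ and the scaling take charts to charts.

\begin{lemma}\label{lift}
For every parabolic $\cC\ne\cD$ there is a $B(\cC)$-equivariant normalised lift over $V_\cC$ such that
\begin{equation}\label{homog}
\psi(\lambda\tau)=\lambda\big(\psi(\tau)+g(x(\tau))\log\lambda\big),
\end{equation}
where $g:V_\cC\to\Lambda_\cC$ is a polynomial of weight one.
\end{lemma}
{\bf Proof.} We use induction on the rank $r$ of $\cC$, the case $r=0$ being trivial. By (ii), a non-zero point of $V_\cC$ is the centre of a chart $\tau=\Phi'(\tau',b')$ of $\cC$ with a smaller subcategory $\cC'$. By Lemma \ref{glue}, $\cC'$ is parabolic in $\cD$. Let $\psi'$ be a normalised lift for $\cC'\subset\cD$.

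The functional $Z_\tau-\psi'(\tau')|_{K(\cC)}$ vanishes on $K(\cC')$. It is holomorphic on the whole domain of the chart, being $b'$ plus a difference of tame lifts. Extend it to $K$ by a fixed linear rule, add $\psi'(\tau')$, and extend the result equivariantly to the $P(\cC)$-translates of the chart. This is a lift near the chosen point. It is tame, because by (C3), modulo $P(\cC')$, only finitely many translates contribute to a given cell.

So the tame lifts form a torsor under $\cO\otimes\Lambda_\cC$ on $V_\cC\setminus0$. This torsor is preserved by $\psi\mapsto\lambda^{-1}\psi(\lambda\tau)$, so its class in $H^1(V_\cC\setminus0,\cO)\otimes\Lambda_\cC$ has weight one. For $r\ne2$ this group vanishes. For $r=2$ it consists of Laurent series in monomials of negative weight. In both cases the class is zero, and there is a tame lift $\psi$ over $V_\cC\setminus0$.

Let $E$ be the generator of the scaling. Then $E\psi-\psi$ is a holomorphic map $V_\cC\setminus0\to\Lambda_\cC$. Expand it as $\sum g_w$ by weights, using a Laurent series if $r=1$. Subtracting $\sum_{w\ne1}g_w/(w-1)$ from $\psi$, we obtain (\ref{homog}) with $g=g_1$. Averaging over $B(\cC)/P(\cC)$ makes $\psi$ equivariant. Finally, the cells are invariant under real $\lambda>0$, and $\psi$ is bounded on each of them over the unit sphere. Hence (\ref{homog}) shows that $\psi$ is normalised. $\Box$

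\begin{lemma}\label{exist}
Every sequence $\sigma_i$ with $\|\sigma_i\|=1$ has a subsequence which, after applying elements of $P$, lies in one chart and tends to its centre.
\end{lemma}
{\bf Proof.} Passing to a subsequence and applying one rotation, we may assume that the phases of all $\sigma_i$ stay at a fixed distance from the integers. By (B) we may also assume that they have the same heart $\cA$, and that $Z_{\sigma_i}\to b_0\ne0$. On each simple object $b_0$ is either zero or has positive imaginary part. Let $\cC$ be generated by the objects of the first kind, and let $F_j$ be the others.

Take $\psi$ from Lemma \ref{lift} and denote by $\cB_\tau$ the heart of $\tau$. The numbers $\psi(\tau)(F_j(\cB_\tau))$ are $P(\cC)$-invariant, so they tend to zero with $x(\tau)$. For small $O$ the charge $b+\psi(\tau)$ is therefore close to $b_0(F_j)$ on $F_j(\cB_\tau)$. Together with the heart $\cA(\cB_\tau)$ it defines a stability condition $\Phi(\tau,b)$. The map $\Phi$ is $B(\cC)$-equivariant. Properties (C1)--(C3) hold because $\cB_\tau$ is a Serre subcategory of $\cA(\cB_\tau)$.

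It remains to check continuity. The semistable objects of phase $1$ for $\sigma=\Phi(\tau,b)$ lie in $\cC$. The heart of any nearby $\sigma'$ is the tilt in a torsion class made of such objects, so it is reached by simple tilts inside $\cC$. It is thus of the form $\cA(\cB')$, and $\sigma'$ restricts to some $\tau'$ close to $\tau$. Hence $\sigma'=\Phi(\tau',Z_{\sigma'}-\psi(\tau'))$. Both sides are locally parametrised by the central charge, so $\Phi$ is a local homeomorphism.

The restrictions $\tau_i$ of the $\sigma_i$ satisfy $\|\tau_i\|\to0$. By (i), the $\sigma_i$ tend to the centre of this chart. $\Box$

\begin{lemma}\label{compat}
(a) Near any point of $O$, a chart becomes a chart centred at that point after a holomorphic change of coordinates.

(b) Given two charts, there are finitely many germs of biholomorphisms from the first centre to the second (possibly none) with the following property. Near the centres, two points off the mirrors represent the same point of $\Stab(\cD)/P$ if and only if one of these germs takes the first point to the second.
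\end{lemma}
{\bf Proof.} (a) Only a point $(x_0,b)$ with $x_0\ne0$ needs attention. By (ii), $x_0$ is the centre of a chart $\tau=\Phi'(\tau',b')$ of $\cC$ with subcategory $\cC'$. For a normalised lift $\psi'$ for $\cC'\subset\cD$, put
$$b''=b+\psi(\tau)-\psi'(\tau')\in\Lambda_{\cC'}.$$
This function is $P(\cC')$-invariant and bounded, so it is holomorphic near our point. Its restriction to $K(\cC)$ is $b'$ plus a function of $x(\tau')$. Hence $(x(\tau'),b'')$ are local coordinates. Properties (C1)--(C3) for the composite follow from those for $\Phi$ and $\Phi'$.

(b) Suppose that $\gamma\,\Phi(\tau,b)=\Phi'(\tau',b')$ with $\gamma\in P$. Modulo $P(\cC)$ and $P(\cC')$, we can take $\tau$ and $\tau'$ in fixed finite sets of cells. Then by (C3) $\gamma$ belongs to a fixed finite set. After shrinking the charts, we need only consider those $\gamma$ which occur arbitrarily close to the centres.

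The simple objects of $\tau$ and $\tau'$ then have arbitrarily small mass, so (C2) gives $\gamma\cC=\cC'$ and $\gamma\tau=\tau'$. By (i), the induced biholomorphism $V_\cC^\reg\to V_{\cC'}^\reg$ and its inverse tend to zero at the origin. Hence both extend holomorphically near it. Since $\gamma\psi$ is a normalised lift for $\cC'$, the formula
$$(x,b)\mapsto(\gamma x,\ \gamma b+\gamma\psi-\psi')$$
defines a germ of a biholomorphism between the centres. Under this germ, $\gamma\Phi$ and $\Phi'$ have the same central charge and agree at some point. They coincide because $\tilde O$ is connected. $\Box$

\medskip

Glue the domains $O$ of all charts along these germs. By Lemma \ref{compat}, the gluing relation is closed and is locally a finite union of graphs of biholomorphisms. The result is a connected Hausdorff complex orbifold $Y$. It contains $U=\Stab(\cD)/P$ as the complement to the mirrors of the charts.

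The action of $W$ and the scaling extend to $Y$. By Lemma \ref{centre} the scaling factors through an action of $\C^*$. By (C2) and (C3), the function $\|\sigma\|$ is bounded above and below near each point of $Y$, so this action is proper. Lemma \ref{exist} now shows that
$$\Pi=Y/\C^*$$
is a compact complex orbifold of dimension $n-1$.

\section{The roots as functions on the stability space}

By (C) we have $\pi_1(U)=P$. Therefore $H_1(U,\Z)$ has a basis $e_\a$, $\a\in R_+$, where $e_\a$ is the class of $T^2$ for any conjugate $T$ of a standard generator that maps to the reflection $s_\a$.

A generic point of $Y\setminus U$ has a chart with $\cC$ generated by one spherical object $S$. The meridian there is $T_S^2$. Thus $Y\setminus U$ is a union of divisors $H_\a$, where $H_\a$ consists of the components with meridian $e_\a$. By Lemma \ref{parab}, in any chart the non-empty $H_\a$ are exactly the mirrors of a root subsystem of rank less than $n$. In particular, divisors with independent roots meet transversally, and $H_{\a_1},\dots,H_{\a_n}$ have no common point. The first $n-1$ of them meet at the point $p$ where $S_1,\dots,S_{n-1}$ are massless.

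\begin{lemma}\label{roots}
For each $\a\in R_+$ there is a holomorphic function $f_\a$ of weight $2/m$ on $Y$ whose divisor is $H_\a$.
\end{lemma}
{\bf Proof.} The class $e_\a^*\in H^1(U,\R)$ of the dual basis has residue $H_\a$, so $[H_\a]=0$ in $H^2(Y,\R)$. By the Gysin sequence, the class of the corresponding divisor in $\Pi$ is a multiple of the Euler class of $Y\to\Pi$. Since $W$ permutes the $H_\a$ transitively, they all have the same class $\eta\in H^2(\Pi,\R)$. This class is non-negative on every irreducible curve, because some $H_\a$ does not contain the curve.

We claim that $\Pi$ is a Moishezon space. Consider the flag of strata
$$\Pi=\Pi_0\supset\Pi_1\supset\dots\supset\Pi_{n-1},$$
where $\Pi_j$ is the connected component of the image of $H_{\a_1}\cap\dots\cap H_{\a_j}$ that contains the image of $p$. It is a suborbifold of codimension $j$. The top power of $\eta$ on $\Pi_j$ is positive, since the next divisors up to $H_{\a_{n-1}}$ cut out a non-empty finite set in it.

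The curve $\Pi_{n-2}$ is projective. Suppose that $\Pi_{j+1}$ is Moishezon and $d=\dim\Pi_j\ge2$. The orbifold line bundle $L=\cO(\Pi_{j+1})$ on $\Pi_j$ restricts to $\Pi_{j+1}$ with class $\eta$, which is nef and big. By the asymptotic Riemann--Roch theorem \cite[VI.2.15]{Ko}, $h^1(\Pi_{j+1},L^l)=O(l^{d-2})$, while $h^0(\Pi_{j+1},L^l)$ grows as $l^{d-1}$ along an arithmetic progression. Write $\chi'=h^0-h^1$. The restriction sequence gives
$$\chi'(\Pi_j,L^l)\ge\chi'(\Pi_j,L^{l-1})+\chi'(\Pi_{j+1},L^l).$$
Summing over $l$, we see that $h^0(\Pi_j,L^l)$ grows as $l^d$. So $\Pi_j$ is Moishezon, and the claim follows.

The meridians generate $H_1(U)$, so $H^1(Y,\R)=0$ and $H^1(\Pi,\R)=0$. Quotient singularities are rational, so Hodge theory on a projective modification of $\Pi$ gives $H^1(\Pi,\cO)=0$. Hence a line bundle on $\Pi$ with zero real Chern class is torsion. It follows that some multiple $lH_\a$ is the divisor of a homogeneous function on $Y$.

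The winding numbers of this function along the meridians show that it represents the class $le_\a^*$. It therefore has an $l$-th root $f_\a$. By Lemma \ref{centre}, the rotation through the angle $\pi m$ is a loop in $U$ representing the full twist, whose class is $\sum_\a e_\a$. Along this loop $f_\a$ winds once, so its weight is $2/m$. $\Box$

\begin{lemma}\label{iso}
The map $f=(f_{\a_1},\dots,f_{\a_n})$ is an isomorphism from $Y$ to $\C^n\setminus0$.
\end{lemma}
{\bf Proof.} The form $\Omega=dZ(S_1)\wedge\dots\wedge dZ(S_n)$ is $P$-invariant, has weight $n$, and does not vanish on $U$. In a chart $(y,b)$ at a generic point of $H_\a$ we have $Z(S)=y^{N-1}$, so $\Omega$ vanishes there to order $N-2$. Hence
$$J=\frac{df_{\a_1}\wedge\dots\wedge df_{\a_n}}{\Omega}\prod_{\a\in R_+}f_\a^{N-2}$$
is holomorphic on $Y$. Since $|R_+|=nh/2$, its weight is
$$\frac2m\Big(n+(N-2)\frac{nh}2\Big)-n=0.$$
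So $J$ is a holomorphic function on the compact space $\Pi$, and is constant. It is non-zero at $p$. Indeed, the first $n-1$ functions are coordinates transversal to the orbit of $p$, and the last one is non-zero and has non-zero weight.

Thus $f$ is a local biholomorphism on every chart, and in particular the orbifold groups are trivial. The map $f$ is homogeneous and avoids the origin, so it is proper as a map to $\C^n\setminus0$. It is therefore a covering of this simply connected space. $\Box$

\medskip

We can now finish the proof of Theorem \ref{main}. Under $f$ the scaling becomes scalar multiplication. So $W$ acts linearly and all the $f_\a$ are linear forms. The chart of Lemma \ref{exist} with $S_i$ massless is $T_{S_i}$-equivariant, so $s_{\a_i}$ acts as a reflection with mirror $f_{\a_i}=0$. These $n$ mirrors are independent and the Dynkin diagram is a tree. The Coxeter relations therefore identify $\C^n$ with $V$, and each $H_\a$ with the mirror of $s_\a$. This gives the isomorphism $x:U\to V^\reg$ and statement (ii). Statement (i) follows from homogeneity and the compactness of $\Pi$.

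Let $\nabla=d+\Gamma$ be the connection on $V^\reg$ whose flat coordinates are the central charges. The tensor $\Gamma$ is $W$-invariant and homogeneous of degree $-1$. By (\ref{homog}), at a generic point of a mirror the flat coordinates can be taken to be $y^{N-1}$ and $b_j+g_j\,y^{N-1}\log y$ with constants $g_j$. The only non-zero covariant derivative of the coordinate fields is then
$$\nabla_{\p_y}\p_y=\frac{N-2}{y}\,\p_y+(N-1)\,y^{N-3}\sum_jg_j\,\p_{b_j}.$$
So $\Gamma$ has a simple pole with polar part $\a\otimes\a\otimes\xi/\a(x)$, where $\xi$ is a vector field along the mirror with $\a(\xi)=N-2$. Invariance under $s_\a$ gives $s_\a\xi=-\xi$, that is, $\xi=\nu\a^\vee$. Hence $\Gamma(u,v)-\nu\,u*v$ is holomorphic on $V$. Being homogeneous of degree $-1$, it vanishes. Thus $\nabla=\nabla^\nu$, which proves Theorem \ref{main}.

For Corollary \ref{cor}, take a chart centred at a point of $X^\reg$. In it $X$ is given by $x(\tau)=0$, and the limit of the central charge on $X$ is $b$. The fields $\p_{b_j}$ are holomorphic, tangent to all the mirrors through $X$, and parallel for $\nabla^\nu$. By the Feigin--Veselov formula (\ref{restr}), the equation $\p_uv+\nu\,u*v=0$ for these fields becomes $\p_uv+\nu\,u*_Xv=0$ on $X^\reg$. This says that the $b_j$ are twisted periods of the restriction.

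\section{The derived category and oscillatory integrals}

Let $Q$ be connected. Choose basic invariants $t_1,\dots,t_n$ on $M=V/W$ with $\deg t_1=h$. We write $e$ both for the point $(1,0,\dots,0)$ and for the vector field $\p/\p t_1$. For $s\in M$, the line $s-we$, $w\in\C$, meets the discriminant at $n$ points $w=u_1(s),\dots,u_n(s)$, counted with multiplicity. Put $\rho(s)=\max|u_i(s)|$ and let $x(s)$ be the multivalued inverse of $V\to M$.

We recall two classical facts \cite{L1}. The function $\rho$ vanishes only at the origin, so $|x(s)|^h$ is comparable with $\rho(s)$. For generic $s$ the $u_i$ are distinct, and the roots that vanish at the ends of $n$ disjoint paths from a base point to the $u_i$ form a basis.

Let $v_0$ be an eigenvector of the Coxeter element $c$ with eigenvalue $e^{2\pi i/h}$, scaled so that its image in $M$ is $e$. We fix the branch of $x(s-we)$ asymptotic to $|w|^{1/h}v_0$ as $w\to-\infty$. Define $I:M\to V$ by
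\begin{equation}\label{osc}
\a(I(s))=\int_{-\infty}^{u_i(s)}e^w\,\a(x(s-we))\,dw,
\end{equation}
where $\a$ is the root that vanishes at the end of the path. Lemma \ref{limit} below shows in particular that $I$ is well defined and entire.

The $u_i$ are the critical values of the universal unfolding $F_s(z)$ of the simple surface singularity. The functions $\a(x(s-we))$ are the periods of $d^3z/dF_s$ over the vanishing cycles in $F_s=w$ \cite{L2}. So (\ref{osc}) is the oscillatory integral $\int e^{F_s}d^3z$ over a Lefschetz thimble. We identify $K(D^b(Q))=K$ with the root lattice, so that $\Hom(K,\C)=V$.

\begin{theorem}\label{derived}
There is a biholomorphism $\Stab(D^b(Q))\to M\cong\C^n$ under which the central charge becomes the map $I$ given by the oscillatory integrals.
\end{theorem}

We use Theorem \ref{main} with $N=2k+2$. In this case the twists act on $K$ by reflections. The central charge is then a $W$-equivariant polynomial map $Z_k:V\to V$ of degree $kh+1$, and $\a(Z_k)$ is divisible by $\a^{2k+1}$. Such maps are familiar from \cite{Y, FS}. We regard $Z_k$ also as a multivalued function on $M$.

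\begin{lemma}\label{limit}
After multiplying the isomorphism $x$ of Theorem \ref{main} by a constant, we have
\begin{equation}\label{euler}
\a(Z_k(ke+s))=\int_{-k}^{u_i(s)}\Big(1+\frac wk\Big)^{k-1}\a(x(s-we))\,dw
\end{equation}
for any branch and any path at the end of which $\a$ vanishes. For the fixed branch, $Z_k(ke+s)\to I(s)$ locally uniformly on $M$ as $k\to\infty$.
\end{lemma}
{\bf Proof.} At a generic point of a mirror, the components of $Z_k$ along the mirror are holomorphic on $M$. So is $\a(Z_k)/\a^{2k+1}$, and $\a^2$ is a local coordinate on $M$. Hence the $k$-th derivative of $Z_k$ along $e$ is holomorphic on $V$. It is equivariant of degree one, so it equals $C_kx$ for a constant $C_k$.

Taylor's formula at $w=u_i$ now gives (\ref{euler}) with the extra factor $C_kk^{k-1}/(k-1)!$. In particular $C_k\ne0$, and rescaling $x$ makes this factor equal to one.

For generic $s$ in a compact set, integrate along the real axis up to a fixed point far to the left of all the $u_i$, and then along straight segments. The $n$ integrals are uniformly bounded and converge to (\ref{osc}) by dominated convergence. Their roots form one of finitely many bases, so Montel's theorem applies. $\Box$

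\medskip

Next we compare the two stability spaces, in the spirit of \cite{Q, IQ}. A compact subset of $\Stab(D^b(Q))$ meets finitely many cells. For large $k$, by (\ref{lagr}), the functor $\iota$ preserves $\Hom^i$, $i\le1$, between the objects of each of their hearts. It then takes the simple objects of such a heart to a simple-minded collection, and identifies the heart with a heart in $\cD_N(Q)$. So on any given relatively compact open set we obtain, for large $k$, a continuous map
$$j_k:\Stab(D^b(Q))\dashrightarrow\Stab(\cD_{2k+2}(Q)).$$
It preserves the central charge and acts on the semistable objects by $\iota$. Write the image of $x(j_k\sigma)$ in $M$ as $ke+s_k(\sigma)$.

Kajiura, Saito and Takahashi \cite{KST} constructed a stability condition $\sigma_0$ on which $\mathbb S$ acts by a rotation. By Lemma \ref{centre}, $c$ raises the phases of $j_k\sigma_0$ by $m/h$. Hence $x(j_k\sigma_0)$ and $Z_{\sigma_0}$ lie on the line $\C v_0$. Rescale $\sigma_0$ so that $Z_{\sigma_0}=I(0)=\Gamma(1+1/h)\,v_0$.

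We may still multiply $x$ by a root of unity of degree $kh+1$ without changing $Z_k$. We use this freedom to make $x(j_k\sigma_0)$ a positive multiple of $v_0$. On that ray $Z_k$ is monotone, and $I(te)=e^tI(0)$. So Lemma \ref{limit} gives $s_k(\sigma_0)\to0$.

\begin{lemma}\label{bound}
The maps $s_k$ are locally uniformly bounded on $\Stab(D^b(Q))$.
\end{lemma}
{\bf Proof.} The open set where $Z_\sigma\in V^\reg$ is the complement of a hypersurface. It is connected and contains $\sigma_0$. By the maximum principle it is enough to work in this set. Take a coordinate ball $|z|\le2$ in it, and suppose that $s_k$ is bounded at its centre. It suffices to prove that $s_k$ is bounded on compact subsets of $|z|<1$. We write $u_i$ and $\rho$ for their values at $s_k(z)$, and $C$ for constants independent of $k$.

Apply (\ref{euler}) to the segment $w=-k+\theta(k+u_i)$, $0\le\theta\le1$. On this segment $|u_j-w|\le3\rho+k(1-\theta)$ for all $j$, so $|x(s_k-we)|\le C(1+\rho+k(1-\theta))$. All the numbers $|\a(Z_\sigma)|$ are bounded below on the ball. We obtain, at generic points and then by continuity everywhere,
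\begin{equation}\label{lower}
1\le C\,(1+\rho)\,|1+u_i/k|^k,\qquad i=1,\dots,n.
\end{equation}

We first deduce a rough bound. If $\a,\beta$ and $\a+\beta$ are roots, the function $-\a/\beta$ of $x(j_k\sigma)$ omits the values $0$ and $1$. Its value at $\sigma_0$ does not depend on $k$. By Schottky's theorem, $x(j_k\sigma)$ stays in a compact subset of $V^\reg/\C^*$ on our ball. So the numbers $|1+u_i/k|$ are comparable with each other, and (\ref{lower}) bounds them from below. Harnack's inequality for the pluriharmonic function $\sum_i\log|1+u_i/k|$ then gives $|1+u_i/k|\le C$ for $|z|\le1$.

Let $A$ be the maximum of $(1-|z|)^2\rho(z)$ on the unit ball, attained at $z_0$, and put $\delta=1-|z_0|$. For $|z|\le1-\delta/2$ we have $\rho\le4A/\delta^2$. By (\ref{lower}), on this smaller ball the numbers
$$g_i=\frac{e^{-\varepsilon}}{1+u_i/k},\qquad\text{where}\quad\varepsilon=\frac Ck\big(1+\log(1+4A/\delta^2)\big),$$
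lie in the open unit disc. At the centre $|1-g_i(0)|\le C\varepsilon$.

We use the Schwarz lemma for multivalued functions, as in \cite{NR}. Let $a=g_i(z_0)$. The product $\prod_j(g_j-a)/(1-\bar ag_j)$ is holomorphic, bounded by $1$, and zero at $z_0$. So its modulus at the centre is at most $1-\delta/2$. Hence one of the values $g=g_j(0)$ satisfies
$$|a-g|\le\Big(1-\frac\delta{2n}\Big)|1-\bar ag|\le\Big(1-\frac\delta{2n}\Big)\big(1-|g|^2+|a-g|\big).$$
This gives $|1-a|\le C\varepsilon/\delta$. Since $u_i/k=(1+u_i/k)(1-a)+e^{-\varepsilon}-1$ at $z_0$, it follows that $\rho(z_0)\le Ck\varepsilon/\delta$. Therefore
$$A\le C\delta\big(1+\log(1+4A/\delta^2)\big)\le C'\big(1+\log(1+A)\big),$$
and $A$ is bounded independently of $k$. $\Box$

\medskip

We now prove Theorem \ref{derived}. A subsequence of the $s_k$ converges to a holomorphic map $s:\Stab(D^b(Q))\to M$. The branch of $Z_k$ used at $\sigma_0$ is the fixed one. By continuity and Lemma \ref{bound}, the same is true on any connected compact set containing $\sigma_0$, once $k$ is large. So Lemma \ref{limit} gives
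$$I(s(\sigma))=Z_\sigma .$$
In particular the Jacobian of $I$ is not identically zero. It is a limit of non-vanishing Jacobians, so it vanishes nowhere. Hence $s$ is a local biholomorphism. Since $M$ is simply connected, it remains to show that $s$ has the path lifting property.

Suppose that $\sigma_t$, $t<t_0$, is a path such that $s(\sigma_t)$ converges as $t\to t_0$. The maps $Z_k(ke+\cdot)$ are uniformly invertible near the limit point. So, by Theorem \ref{main}, there is $r>0$ with the following property. For each $t$ close to $t_0$ and all sufficiently large $k$, the ball of radius $r$ about $Z_{\sigma_t}$ lifts to $\Stab(\cD_{2k+2}(Q))$ through $j_k\sigma_t$.

Rotate $\sigma_t$ so that its phases keep a distance from the integers depending only on $Q$. The classes of the simple objects of its heart form one of finitely many bases of roots. Shrink the charge of one simple object $S$ linearly to zero, keeping the others fixed. This path of charges has length at most $C|Z(S)|$. Its lift keeps $\iota S$ stable, and so has no end point. Hence $|Z(S)|\ge r/C$ for every simple $S$, and the imaginary parts $\operatorname{Im}Z(S)$ are bounded below independently of $t$.

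It follows that a ball of fixed radius about $Z_{\sigma_t}$ lifts to $\Stab(D^b(Q))$ through $\sigma_t$. The path therefore extends to $t_0$. Thus $s$ is a covering of $M$, and so an isomorphism. This ends the proof of Theorem \ref{derived}.

\section{Concluding remarks}

For a Dynkin quiver, both the Frobenius manifold $M$ and its almost dual now have a description by stability conditions. In this description the restricted $\vee$-systems of \cite{FV}, including the exceptional ones coming from $E_6$, $E_7$ and $E_8$, govern the central charges that survive when a parabolic subcategory becomes massless.

Corollary \ref{cor} identifies these charges but does not describe the whole stability space of the quotient $\cD/\cC$. It would be useful to know whether that space is a covering of the corresponding stratum, as the results of \cite{BMQS} suggest.

We have treated only integer $N$. The conjecture of Ikeda and Qiu for $q$-stability conditions with non-integer parameter is not proved here. An extension of our method would require the analogues of (A)--(C) in that setting.

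Another natural problem is the case of affine quivers, where one expects the orbit spaces of the extended affine Weyl groups. The finiteness properties behind Lemma \ref{exist} fail there, and further boundary strata will be needed.

\begin{thebibliography}{99}

\bibitem{AMY} T. Adachi, Y. Mizuno, D. Yang, {\it Discreteness of silting objects and $t$-structures in triangulated categories.} Proc. London Math. Soc. 118 (2019).

\bibitem{BMQS} A. Barbieri, M. M\"oller, Y. Qiu, J. So, {\it Quadratic differentials as stability conditions: collapsing subsurfaces.} J. Reine Angew. Math. 810 (2024).

\bibitem{BMS} A. Barbieri, M. M\"oller, J. So, {\it A smooth compactification of spaces of stability conditions: the case of the $A_n$-quiver.} Preprint (2023).

\bibitem{Bo} B. Bolognese, {\it A local compactification of the Bridgeland stability manifold.} Adv. Geom. 23 (2023).

\bibitem{Br1} T. Bridgeland, {\it Stability conditions on triangulated categories.} Ann. of Math. 166 (2007).

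\bibitem{Br2} T. Bridgeland, {\it Stability conditions and Kleinian singularities.} Int. Math. Res. Not. (2009).

\bibitem{BQS} T. Bridgeland, Y. Qiu, T. Sutherland, {\it Stability conditions and the $A_2$ quiver.} Adv. Math. 365 (2020).

\bibitem{BS} T. Bridgeland, I. Smith, {\it Quadratic differentials as stability conditions.} Publ. Math. IH\'ES 121 (2015).

\bibitem{BPPW} N. Broomhead, D. Pauksztello, D. Ploog, J. Woolf, {\it Partial compactification of stability manifolds by massless semistable objects.} Preprint (2022).

\bibitem{CHL} W. Couwenberg, G. Heckman, E. Looijenga, {\it Geometric structures on the complement of a projective arrangement.} Publ. Math. IH\'ES 101 (2005).

\bibitem{CB} W. Crawley-Boevey, {\it Exceptional sequences of representations of quivers.} CMS Conf. Proc. 14 (1993).

\bibitem{D} B. Dubrovin, {\it On almost duality for Frobenius manifolds.} Amer. Math. Soc. Transl. Ser. 2, 212 (2004).

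\bibitem{FS} M. Feigin, A. Silantyev, {\it Singular polynomials from orbit spaces.} Compos. Math. 148 (2012).

\bibitem{FV} M.V. Feigin, A.P. Veselov, {\it Logarithmic Frobenius structures and Coxeter discriminants.} Adv. Math. 212 (2007); math-ph/0512095.

\bibitem{HKK} F. Haiden, L. Katzarkov, M. Kontsevich, {\it Flat surfaces and stability structures.} Publ. Math. IH\'ES 126 (2017).

\bibitem{I} A. Ikeda, {\it Stability conditions on $CY_N$ categories associated to $A_n$-quivers and period maps.} Math. Ann. 367 (2017).

\bibitem{IQ} A. Ikeda, Y. Qiu, {\it $q$-Stability conditions on Calabi--Yau-$\mathbb X$ categories and twisted periods.} arXiv:1807.00469.

\bibitem{J} H. Jin, {\it Reductions of triangulated categories and simple-minded collections.} J. London Math. Soc. 107 (2023).

\bibitem{KST} H. Kajiura, K. Saito, A. Takahashi, {\it Matrix factorizations and representations of quivers II: type ADE case.} Adv. Math. 211 (2007).

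\bibitem{Ke} B. Keller, {\it Deformed Calabi--Yau completions.} J. Reine Angew. Math. 654 (2011).

\bibitem{KQ} A. King, Y. Qiu, {\it Exchange graphs and Ext quivers.} Adv. Math. 285 (2015).

\bibitem{Ko} J. Koll\'ar, {\it Rational curves on algebraic varieties.} Springer, 1996.

\bibitem{L1} E. Looijenga, {\it The complement of the bifurcation variety of a simple singularity.} Invent. Math. 23 (1974).

\bibitem{L2} E. Looijenga, {\it A period mapping for certain semi-universal deformations.} Compos. Math. 30 (1975).

\bibitem{NR} A. Nokrane, T. Ransford, {\it Schwarz's lemma for algebroid multifunctions.} Complex Variables 45 (2001).

\bibitem{Q} Y. Qiu, {\it Stability conditions and quantum dilogarithm identities for Dynkin quivers.} Adv. Math. 269 (2015).

\bibitem{QW} Y. Qiu, J. Woolf, {\it Contractible stability spaces and faithful braid group actions.} Geom. Topol. 22 (2018).

\bibitem{ST} P. Seidel, R. Thomas, {\it Braid group actions on derived categories of coherent sheaves.} Duke Math. J. 108 (2001).

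\bibitem{T} A. Takahashi, {\it Matrix factorizations and representations of quivers I.} math/0506347.

\bibitem{Y} M. Yoshinaga, {\it The primitive derivation and freeness of multi-Coxeter arrangements.} Proc. Japan Acad. Ser. A 78 (2002).

\end{thebibliography}

\end{document}
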